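\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,latexsym}
\newtheorem{Thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{Prop}{Proposition}
\newcommand{\qed}{\hfill $\Box$}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\title{On primes having a prescribed primitive point on an elliptic curve with complex multiplication}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
{\def\thefootnote{}
\footnote{{\it 2020 Mathematics Subject Classification}. 11G05, 11G15, 11N13, 11R45.}}
\begin{abstract}
\noindent
Let $E/\Q$ be an elliptic curve with complex multiplication and let $P\in E(\Q)$ have infinite order. We show that, unless there is an obstruction at finite level, $P$ generates $E(\F_p)$ for a set of primes $p$ of positive lower density. This is the qualitative form of the Lang--Trotter primitive point conjecture for all such curves. The main step concerns the supersingular primes, which the method of Gupta and Murty does not reach. We use the Riemann Hypothesis for Dedekind zeta functions, which has recently been proved.
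\end{abstract}

\section{Introduction}
Let $E$ be an elliptic curve over $\Q$ and $P$ a rational point of infinite order. For a prime $p$ of good reduction let $i_p$ be the index in $E(\F_p)$ of the subgroup generated by $P$. Let ${\cal P}_{E,P}$ be the set of primes with $i_p=1$, the primes for which $P$ is a {\it primitive point}. (The letters $p,q,\ell$ always denote primes.)

For the multiplicative group the corresponding question is Artin's. Under the Riemann Hypothesis for Dedekind zeta functions (GRH) it was answered by Hooley \cite{Ho}. Lenstra \cite{Le} extended the answer to arithmetic progressions, and Moree \cite{Mo} evaluated the resulting density. GRH has now been proved, following work of OpenAI (see \cite[Theorem 1.1]{Liu}). The results marked (GRH) below are thus unconditional; we keep the mark to show where that theorem enters.

In 1977 Lang and Trotter \cite{LT} conjectured that ${\cal P}_{E,P}$ has density $\lim_{w\to\infty}\delta_w$, where $\delta_w$ is the density of the primes for which $i_p$ has no prime factor $\le w$. Here GRH alone has not sufficed. The basic result is due to Gupta and Murty.

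\begin{Thm} {\rm \cite{GM}. (GRH).}
Let $E$ have complex multiplication by the ring of integers of a field $K$. Then the set of primes in ${\cal P}_{E,P}$ that split in $K$ has a natural density.
\end{Thm}

This says nothing about the primes inert in $K$, that is, the supersingular primes. Moreover the density can be zero for a reason that affects the split primes only. For example, if $E$ is $y^2=x^3+n^2x$ or $y^2=x^3+n^3$, then $E(\F_p)$ is non-cyclic at every split prime. Our main result covers all curves with complex multiplication and all points.

\begin{Thm} {\rm (GRH).}
\label{main}
Let $E/\Q$ have complex multiplication by an order of an imaginary quadratic field $K$, and let $P\in E(\Q)$ have infinite order. The following are equivalent.
\begin{itemize}
\item[i)] ${\cal P}_{E,P}$ has positive lower density;
\item[ii)] ${\cal P}_{E,P}$ is infinite;
\item[iii)] for every $w$ there are infinitely many $p$ such that $i_p$ has no prime factor $\le w$.
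\end{itemize}
\end{Thm}
In particular, ${\cal P}_{E,P}$ has positive lower density exactly when the density predicted by Lang and Trotter is positive. For the supersingular primes in a progression we have a criterion that can be checked at a single prime.

\begin{Thm} {\rm (GRH).}
\label{main1}
Let $E,P,K$ be as in Theorem {\rm\ref{main}}, with $K\ne\Q(\sqrt{-3})$. Let $(a,f)=1$ and let $(a+1,f)$ have no odd prime factor. Suppose that $(i_p,6)=1$ for one supersingular prime $p\ge5$ with $p\equiv a\pmod f$. Then the supersingular primes $p\equiv a\pmod f$ in ${\cal P}_{E,P}$ have positive lower density.
\end{Thm}
We do not obtain the conjectured value of the density, and we prove nothing for curves without complex multiplication.

At a supersingular prime $p\le x$ the group $E(\F_p)$ has order $p+1$. GRH controls the prime factors of $i_p$ up to about $x^{1/4}$, and heights control those beyond about $x^{2/3}$. We avoid the range in between by finding primes for which $p+1$ has no prime factor in it. These primes must also satisfy conditions at $2$ and $3$, which are in general non-abelian, and for such conditions the factorization of $p+1$ is not known. We therefore give each $p$ a weight of Chebyshev type (compare Goldfeld \cite{Go}), whose total over any Chebotarev set can be computed. The primes with a suitable factorization carry more than half of the weight. Hence they meet every Chebotarev set of relative density $\ge1/2$. Section \ref{alg} shows that this density can be reached whenever the split primes fail.

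The analytic input is a bilinear estimate for shifted primes, proved in Section \ref{bil}. Estimates of this kind are due to OpenAI \cite{OA1,OA2}, who treated $p-1$; see \cite{HLWW} for other shifts. The marked prime factors, the determinant equation, the padding by further primes, the removal of points close to rationals and the use of a high moment are their ideas. We give a full proof of the version we need, in which their moment calculation is replaced by two applications of the matrix Chernoff inequality. The theorems are proved in Section \ref{proof}, and examples are given in Section \ref{applic}.

\section{Some facts on division fields}
\label{alg}
From now on $E,P,K$ are as in Theorem \ref{main}, and implied constants may depend on them. We put $L=\log x$. Let $G={\rm Gal}(\overline\Q/\Q)$, let $G_K$ be the subgroup fixing $K$, and let $\chi:G\to\widehat\Z^*$ be the cyclotomic character. Elements outside $G_K$ will be called {\it inert}.

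The rational $\ell$-adic Tate module is free of rank one over $K\otimes\Q_\ell$. The group $G_K$ acts on it linearly, inert elements act conjugate-linearly, and the determinant is $\chi$. This has two consequences.
\begin{itemize}
\item An inert $\sigma$ has trace $0$. So it has the eigenvalue $1$ on $E[\ell]$ if and only if $\chi(\sigma)\equiv-1\pmod\ell$.
\item Let $\iota$ be a complex conjugation. For $\tau\in G_K$ the element $\tau^\natural=\tau\iota\tau\iota$ acts on every $E[\ell]$ as the scalar $\chi(\tau)$.
\end{itemize}

Choose $P_\ell$ with $\ell P_\ell=P$ and put $\xi_\ell(\sigma)=\sigma P_\ell-P_\ell$. Call $\sigma$ {\it $\ell$-good} if $\xi_\ell(\sigma)$ generates $E[\ell]/(\sigma-1)E[\ell]$. If $\sigma$ is a Frobenius element at a good prime $p\ne\ell$, then this quotient is isomorphic to $E(\F_p)/\ell E(\F_p)$, with $\xi_\ell(\sigma)$ corresponding to $P$. Thus $\sigma$ is $\ell$-good if and only if $\ell\nmid i_p$.

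For $c\in\widehat\Z^*$ let $\delta(c)$ be the proportion, in Haar measure, of elements of $\chi^{-1}(c)$ that are both $2$-good and $3$-good. Call $c$ {\it favourable} if $\chi^{-1}(c)$ consists of inert elements, $c\not\equiv-1\pmod\ell$ for every $\ell\ge5$, and $\delta(c)\ge1/2$.

\begin{lem}
\label{dich}
Suppose that $\sigma_0$ is inert, $2$-good and $3$-good. Then there is either a favourable $c$, or an element of $G_K$ that is $\ell$-good for every $\ell$. If $K\ne\Q(\sqrt{-3})$, there is a favourable $c$ that differs from $\chi(\sigma_0)$ only at odd primes $\ell$ with $\chi(\sigma_0)\equiv-1\pmod\ell$.
\end{lem}
{\it Proof}. Let $\Gamma\subseteq S_4$ be the image of $G$ acting on $P_2+E[2]$. An inert element is $2$-good if and only if it acts as a $4$-cycle. So $\Gamma$ is cyclic of order $4$, dihedral of order $8$, or $S_4$. In the last case the image of $G_K$ in ${\rm Aut}\,E[2]=S_3$ is abelian of index at most $2$, hence is $A_3$. The inert elements are then the odd permutations, and exactly half of each inert fibre of $\chi$ is $2$-good.

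Put $\omega=\chi\bmod3$. If $E[3]$ is reducible, its composition factors are $\epsilon$ and $\epsilon\omega$ for some $\epsilon:G\to\{\pm1\}$. Inert elements have trace $0$, so this forces $K=\Q(\sqrt{-3})$. Conversely, if $K=\Q(\sqrt{-3})$, then $E$ is isogenous over $\Q$ to a curve $y^2=x^3+n$. Then $E[3]$ is reducible, and the factors are the characters of $\Q(\sqrt n)$ and $\Q(\sqrt{-3n})$.

Let $c_0$ be obtained from $\chi(\sigma_0)$ by multiplying the $\ell$-component by $4$ whenever $\ell\ge5$ and $\chi(\sigma_0)\equiv-1\pmod\ell$. Then $c_0\not\equiv-1\pmod\ell$ for all $\ell\ge5$. Every quadratic character of $G$ takes on $\chi^{-1}(c_0)$ its value at $\sigma_0$.\\

\noindent i) The case $\Gamma\ne S_4$. Being a $4$-cycle is now decided by quadratic characters, so all of $\chi^{-1}(c_0)$ is inert and $2$-good. If $c_0\equiv1\pmod3$, then $\delta(c_0)=1$. Assume that $c_0\equiv-1\pmod 3$.

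The module $E[3]$ has no trivial composition factor. Indeed, otherwise $n$ or $-3n$ would be a square. Also $n$ would be a cube, because $E$, and hence every isogenous curve, has a rational point of order $2$. So $E$ would be isogenous to $y^2=x^3+1$ or $y^2=x^3-27$, which have rank $0$.

Let $N\subseteq E[3]$ be the group of translations in the image of $G$ on $P_3+E[3]$. It has no trivial quotient, so it consists of products of commutators and lies in the image of $\ker\chi$. Each $\sigma\in\chi^{-1}(c_0)$ has the eigenvalues $1$ and $-1$ on $E[3]$, as does $\sigma_0$. Since $\sigma_0$ is $3$-good, $\sigma_0^2$ is a non-zero translation fixed by $\sigma_0$. Hence $N=E[3]$, or $N$ is a line on which $G$ acts by a quadratic character that is trivial on $\chi^{-1}(c_0)$. In both cases $N$ maps onto $E[3]/(\sigma-1)E[3]$. Therefore $\delta(c_0)=2/3$.\\

\noindent ii) The case $\Gamma=S_4$ and $K\ne\Q(\sqrt{-3})$. As $K$ has class number one, it is unramified at $3$. Change the sign of the $3$-component of $c_0$ if necessary, to get $c\equiv1\pmod3$. Then $\chi^{-1}(c)$ is inert and $\delta(c)=1/2$.\\

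\noindent iii) The case $\Gamma=S_4$ and $K=\Q(\sqrt{-3})$. Suppose first that $E[3]$ has a trivial quotient, or that it has a trivial submodule $\Lambda$ of order $3$ such that $\xi_3$ vanishes in $H^1(G,E[3]/\Lambda)$. In the latter situation choose $P_3$ so that $\xi_3$ has values in $\Lambda$. In both situations $\xi_3$ yields a homomorphism $\psi:G\to\Z/3\Z$ such that an inert $\sigma$ is $3$-good if and only if $\psi(\sigma)\ne0$. It is non-zero and factors through $\chi$. Take an element of the pro-$3$ part of $\widehat\Z^*$ outside its kernel, and change the sign of the $3$-component. The resulting $c$ is favourable, with $\delta(c)=1/2$.

In the remaining situations we construct $\sigma_1\in G_K$ that is $2$-good and $3$-good. Let $\kappa_0:G_K\to A_3\cong\Z/3\Z$ be the action on $E[2]$. Any $\sigma_1$ with $\kappa_0(\sigma_1)\ne0$ is $2$-good.

If $\epsilon\notin\{1,\omega\}$, take $\sigma_1$ with $\kappa_0(\sigma_1)\neq0$ and $\epsilon(\sigma_1)=-1$. It has no eigenvalue $1$ on $E[3]$, so it is $3$-good.

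Otherwise $E[3]$ is a non-split extension of $\omega$ by a trivial module $\Lambda$, and $\xi_3\bmod\Lambda$ is a non-zero class. The extension class and $\xi_3\bmod\Lambda$ restrict to non-zero homomorphisms $\kappa_1,\kappa_2:G_K\to\Z/3\Z$. Three subgroups of index $3$ cannot cover a group, so some $\sigma_1$ has all $\kappa_i(\sigma_1)\ne0$. Then $(\sigma_1-1)E[3]=\Lambda$ and $\xi_3(\sigma_1)\notin\Lambda$, so $\sigma_1$ is $3$-good.

Finally let $\tau\in G_K$. Then $\tau^\natural$ is trivial on $E[6]$. Where $\kappa_2$ is defined we have $\kappa_2(\tau^\natural)=0$, since $\omega(\iota)=-1$. So $\sigma_1\tau^\natural$ is $2$-good and $3$-good. The residues $\chi(\tau)\bmod\ell$ for $\ell\ge5$ can be prescribed freely. For each $\ell$ at most two residues give $\sigma_1\tau^\natural$ the eigenvalue $1$ on $E[\ell]$, and we avoid these. \qed\\

We use the effective Chebotarev theorem in the following form \cite{Se}. Under GRH, in a Galois extension of $\Q$ with group ${\cal G}$ and root discriminant $\rho$, the number of $p\le x$ with Frobenius in a union $C$ of conjugacy classes is
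$${|C|\over|{\cal G}|}\,{\rm li}(x)+O\bigl(|C|\sqrt x\log(\rho x)\bigr).$$
Likewise a field of degree $n$ and root discriminant $\rho$ has ${\rm li}(x)+O(n\sqrt x\log(\rho x))$ prime ideals of norm $\le x$. The fields below have degree $\ell^{O(1)}$ and are unramified outside $\ell$ and a fixed set, so $\log\rho\ll\log\ell$. For all large $\ell$ the Galois group of $\Q(E[\ell],P_\ell)$ over $\Q(E[\ell])$ is $E[\ell]$, see \cite{Ri}.

\begin{lem} {\rm (GRH).}
\label{tail}
Let $w$ be large. The number of supersingular $p\le x$ for which $i_p$ has a prime factor $\ell$ with $w<\ell\le x^{0.245}$ or $\ell>x^{0.67}$ is $O(x/(wL)+x^{0.99}L)$.
\end{lem}
{\it Proof}. If $\ell>w$ divides $i_p$, then $p\equiv-1\pmod\ell$ and Frobenius fixes $\ell$ points of $P_\ell+E[\ell]$. So $p$ has $\ell(\ell-1)/2$ primes of degree one in the field $\Q(P_\ell,\zeta_\ell+\zeta_\ell^{-1})$, which has degree $\ell^2(\ell-1)/2$. The number of such $p\le x$ is therefore $O(x/(\ell^2L)+\ell\sqrt xL)$. We sum this over $w<\ell\le x^{0.245}$.

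If $\ell>x^{0.67}$, then $p$ divides the denominator of $nP$ for some $n\le2x^{0.33}$. That denominator has $O(n^2)$ prime factors, which gives $O(x^{0.99})$ primes. \qed\\

The next lemma is essentially contained in \cite{GM}, where the order is maximal.
\begin{lem} {\rm (GRH).}
\label{ord}
Suppose that for every $w$ some element of $G_K$ is $\ell$-good for all $\ell\le w$. Then ${\cal P}_{E,P}$ has positive lower density.
\end{lem}
{\it Proof}. Fix $w_0\ge3$ exceeding the primes that are bad for $E$ or ramified in $K$. Let $\ell>w_0$, and let $\tau$ run through an inertia group at $\ell$. Then $\tau^\natural$ runs through all scalars on $E[\ell]$, and it fixes $E[\ell']$ and $P_{\ell'}$ for $\ell'\ne\ell$. Hence the split primes for which $i_p$ has no prime factor $\le w$ have density
$$\gg\prod_{w_0<\ell\le w}\Bigl(1-{2\over\ell-1}\Bigr)\gg{1\over\log^2w}.$$
It suffices to show that the split primes for which $i_p$ has a prime factor $\ell>w$ have upper density $O(1/w)$.

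For this we may apply an isogeny and assume that the order ${\cal O}$ is maximal. Then $E(\F_p)\cong{\cal O}/(\pi-1)$ with $\pi\bar\pi=p$. If $\ell\mid i_p$, then either $\ell\mid\pi-1$, or there is a prime $\mathfrak l$ of norm $\ell$ with $\mathfrak l\mid\pi-1$ and $P\in\mathfrak lE(\F_p)$. So $(\pi)$ splits completely in $K(E[\ell])$ or in $K(E[\mathfrak l],\mathfrak l^{-1}P)$. These fields have degree $\asymp\ell^2$, so the primes $\ell\le\sqrt x/L^3$ account for $O(x/(wL)+x/L^2)$ primes $p\le x$.

For larger $\ell$ the first alternative allows only $O(x/\ell^2)$ values of $\pi$, which is negligible. In the second alternative the range $\sqrt x/L^3<\ell\le\sqrt xL$ gives $O(x\log L/L^2)$ primes, by the Brun--Titchmarsh inequality in $K$. If $\ell>\sqrt xL$, then $\alpha P$ reduces to zero for some non-zero $\alpha\in{\cal O}$ of norm $O(\sqrt x/L)$. Each $\alpha$ accounts for $O(|\alpha|^2)$ primes, and the total is $O(x/L^2)$. \qed

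\section{A bilinear estimate}
\label{bil}
Let $x$ be large and put $W=\exp(L^{3/4})$. An integer is {\it rough} if it has no prime factor $\le W$. Let ${\cal S}$ and ${\cal Q}$ be the sets of primes in
$$\bigl(\exp(L^{0.02}),\exp(L^{0.04})\bigr]\quad{\rm and}\quad\bigl(\exp(L^{0.08}),\exp(L^{0.1})\bigr],$$
respectively. Both have sum of reciprocals $\asymp\log L$. Put $\nu=10^4$. Let ${\cal K}$ be the set of integers $k=bq$, where $q\in{\cal Q}$ and $b$ is a product of $\nu$ distinct primes of ${\cal S}$. We write $e(t)=e^{2\pi it}$.

\begin{Prop} {\rm (GRH).}
\label{typeII}
Fix $\varepsilon>0$. Let $M\ge W$, $N\ge M\exp(L^{0.3})$ and $x^\varepsilon\le X=MN\le x$. Let $\alpha,\beta$ be bounded by $1$ and supported on the rough integers of $(M,2M]$ and $(N,2N]$, respectively. Suppose that $\gamma=\alpha*\beta$ satisfies
\begin{equation}
\label{hyp}
\Bigl|\sum_{l\equiv c\,({\rm mod}\,r)}\gamma(l)l^{-1-i\tau}\Bigr|\le\exp(-L^{0.2})
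\end{equation}
for all $c$ and all $r,|\tau|\le\exp(L^{0.1})$. Then
$$\sum_h\Bigl|\sum_{k\in{\cal K}}\gamma(kh-1)\Bigr|\ll XL^{-14}.$$
\end{Prop}
We need the following consequence of the matrix Chernoff inequality \cite[Theorem 1.1]{Tr}. Matrix norms are operator norms.
\begin{lem}
\label{cher}
Let $X_i$ be independent random positive semidefinite $n\times n$ matrices with $\|X_i\|\le\rho$ and $\|\sum{\mathbb E}X_i\|\le\mu$. Then $\|\sum X_i\|\le8\mu+\rho L$ with probability at least $1-ne^{-L}$.
\end{lem}

\noindent{\it Proof of Proposition} \ref{typeII}.\\

\noindent i) Reduction to a determinant equation. At the cost of a factor $L$ we restrict $k=bq$ to $Q<q\le2Q$ and $Y<b\le2Y$, where $L^{0.08}\le\log Q\le L^{0.1}$. Put $Z=QY$. By Cauchy's inequality it suffices to show that
\begin{equation}
\label{goal}
\Sigma:=\sum_{k,k'}\sum_h\gamma(kh-1)\overline{\gamma(k'h-1)}\ll ZXL^{-30}.
\end{equation}
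Each inner sum is $O(XL^4/Z)$ by Cauchy's inequality and Shiu's bound \cite{Sh}. Only $O(Z^2\exp(-L^{0.02}))$ pairs have $(k,k')>1$, and we discard them. For coprime $k=bq$ and $k'=b'q'$ the inner sum equals
$$\sum_{l,l'}\gamma(l)\overline{\gamma(l')}\,{\bf 1}[t=k'-k],\qquad t:=kl'-k'l.$$

Put $J=\lfloor L^{0.01}\rfloor$ and $V=\sum_{p\in{\cal S}}1/p$. Let $s_j$ be the sum of the reciprocals of the products of $j$ distinct primes of ${\cal S}$. For $j\le J+\nu$ we have $s_{j-1}\le js_j\le Vs_{j-1}$. Let $d$ run over the products of $J$ distinct primes of ${\cal S}$. Then
\begin{equation}
\label{pad}
{s_{J+\nu}\over s_J}\le\Bigl({V\over J}\Bigr)^{\nu},\qquad{1\over s_J}\sum_{(d,bb')=1}{1\over d}=1+O\bigl(J\exp(-L^{0.02})\bigr).
\end{equation}
We insert the second expression as a factor in $\Sigma$, with negligible error.

Put $\Delta=\exp(2L^{0.05})$, so that $db\le\Delta$. Note that $L$, $Y$ and $\Delta$ are all $Q^{o(1)}$. Put $\eta=1/100$. Let $\mathfrak M\subset{\mathbb R}/\Z$ be the set of points within $Q^{\eta-1}$ of a rational with denominator $\le Q^\eta$, and let $\mathfrak m$ be its complement. The measure of $\mathfrak M$ is at most $2Q^{3\eta-1}$. Fix a smooth $\Phi:{\mathbb R}\to[0,1]$, supported in $[-5,5]$ and equal to $1$ on $[-4,4]$. Then
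\begin{equation}
\label{circle}
{\bf 1}[t=k'-k]=\Phi(t/Z)\Bigl(\int_{\mathfrak M}+\int_{\mathfrak m}\Bigr)e\bigl(\theta(t+k-k')\bigr)\,d\theta.
\end{equation}

\noindent ii) The major arcs. Fix $b,b'$ and $\theta=c/r+\xi\in\mathfrak M$. We claim that the sum over $q,q',l,l'$ is at most $Q^{3/2+4\eta+o(1)}X$. The total contribution of $\mathfrak M$ is then at most $Q^{1/2+7\eta+o(1)}X$, which suffices.

We may include the terms $q=q'$, which give $O(QXL^3)$. Fix the classes of $q'$ and $l$ modulo $r$, at the cost of a factor $Q^{2\eta}$. With these restrictions put
$$\lambda(j)=\sum_{q'l=j}e(-\xi b'q')\gamma(l),\qquad\phi(t)=\Phi(t/Z)e(\xi t).$$
We must bound $\sum_{q,l'}|\gamma(l')|\,|\sum_j\lambda(j)\phi(bql'-b'j)|$. The total variation of $\phi$ is at most $Q^{\eta+o(1)}$, the products $ql'$ are distinct, and $b\asymp b'$. Partial summation and Cauchy's inequality therefore give the bound $Q^{\eta+o(1)}(QX{\cal V})^{1/2}$, where
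$${\cal V}=\max_{1\le h\le11Q}\int\Bigl|\sum_{y<j\le y+h}\lambda(j)\Bigr|^2dy.$$
By Plancherel's theorem and the averaging argument of Saffari and Vaughan \cite{SV},
$${\cal V}\ll(QX)^3\int\Bigl|\sum_j\lambda(j)j^{-1-i\tau}\Bigr|^2\min\Bigl({1\over X},{1\over|\tau|}\Bigr)^2d\tau.$$
The Dirichlet polynomial is the product of a sum over $q'$ and a sum over $l$. The range $|\tau|\le Q$ is negligible by (\ref{hyp}). For $|\tau|>Q$, GRH and partial summation bound the sum over $q'$ by $Q^{-1/2+\eta+o(1)}\log^2|\tau|$. The square of the sum over $l$ has integral $O((1+T/X)L^3)$ over $[-T,T]$, by the mean value theorem. Thus ${\cal V}\le Q^{2+2\eta+o(1)}X$, and the claim follows.\\

\noindent iii) Passage to fractions. Denote by $\kappa(t,k,k')$ the part of (\ref{circle}) coming from $\mathfrak m$. It vanishes for $|t|>5Z$, and
\begin{equation}
\label{kap}
\kappa(t,k,k')={\bf 1}[t=k'-k]+O(Q^{3\eta-1}).
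\end{equation}
Write $l=mn$ and $l'=m'n'$, with $m,m'\in(M,2M]$. As $l,l'$ are rough and $k\ne k'$, we have $0<|t|<W$. Hence $(mn,m'n')=1$. To each term we attach the reduced fractions
$$y={u\over v}={dkn'\over m},\qquad y'={u'\over v'}={dk'n\over m'}.$$
They satisfy $[y,y']:=uv'-u'v=dt$.

A reduced fraction $y$ with rough denominator in $(M,2M]$ is called {\it regular} if the distance from $jy$ to $\Z$ exceeds $Q^{1/3}/M$ for $1\le j\le2MQ^{-3/4}$. If $u/m$ is not regular, then $ju\equiv i\pmod m$ for such a $j$ and some $0<|i|\le2Q^{1/3}$. Since $i$ is a unit mod $m$, this leaves $O(MQ^{-5/12})$ classes $u\bmod m$.

Now fix $d,k,k',t$. We have $um'\equiv dt\pmod m$, so $O(M^2Q^{-5/12})$ pairs $(m,m')$ lead to a $y$ that is not regular. Each pair determines $n'$ modulo $k'm$, and so gives $O(N/(ZM))$ terms. By (\ref{kap}) and symmetry, the terms in which $y$ or $y'$ is not regular contribute at most $ZXQ^{-5/12+3\eta+o(1)}$. We discard them.

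A {\it vertex} is a triple $(y,D,q)$, where $y=u/v$ is regular, $D$ is a product of $J+\nu$ distinct primes of ${\cal S}$ with $D\mid u$, and $q\in{\cal Q}\cap(Q,2Q]$. We call $q$ its {\it label}, and call the vertex {\it active} if $q\mid u$. For active vertices put
$$g(y,D,q)=D^{-1/2}\alpha_v\overline{\beta_{u/(Dq)}},\qquad{\rm so~that}\qquad\|g\|_2^2\ll s_{J+\nu}QX.$$
Consider vertices ${\bf v}=(y,D,q)$ and ${\bf v}'=(y',D',q')$ with $q\ne q'$. Suppose that $d=(D,D')$ has $J$ prime factors and that $b=D/d$ and $b'=D'/d$ lie in $(Y,2Y]$. We then put
$$A({\bf v},{\bf v}')={\sqrt{bb'}\over Y}\,\kappa\bigl([y,y']/d,\,bq,\,b'q'\bigr),$$
and we say that ${\bf v},{\bf v}'$ are {\it joined} if moreover
\begin{equation}
\label{join}
uv'-u'v=D'q'-Dq.
\end{equation}
For all other pairs put $A({\bf v},{\bf v}')=0$. Since $1/d=\sqrt{bb'/(DD')}$, what remains of $\Sigma$ is
\begin{equation}
\label{rest}
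{Y\over s_J}\sum_{{\bf v},{\bf v}'~{\rm active}}g({\bf v})A({\bf v},{\bf v}')\overline{g({\bf v}')}.
\end{equation}
This is four times the mean, over all partitions of the labels into two sets, of the same sum with $q$ in the first set and $q'$ in the second. We fix one partition.

Put $H=5\Delta Z=Q^{1+o(1)}$ and $B=\lfloor M^2/H\rfloor$. Cut ${\mathbb R}$ into the intervals $I=[j/B,(j+1)/B)$, and let $I^+$ be the union of $I$ and its two neighbours. If $A({\bf v},{\bf v}')\neq0$ and $y\in I$, then $y'\in I^+$. Let $A_I$ be the part of $A$ whose rows lie over $I$ and have labels in the first set, and whose columns lie over $I^+$ and have labels in the second. Let $T_I$ be its submatrix of active rows and columns.

The interval $I^+$ contains $O(H)$ of our fractions, and $O(H/Q)$ of them have numerator divisible by a given label. So there are at most $Q^{2+o(1)}$ vertices over $I^+$, and at most $Q^{o(1)}$ active ones with any given label.\\

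\noindent iv) Three properties of $A_I$. We show:
\begin{itemize}
\item[a)] $\|A_I\|\le Q$;
\item[b)] every vertex is joined to $O(J^\nu Q)$ vertices;
\item[c)] no vertex is joined to two active vertices with the same label.
\end{itemize}
For regular $y$ consider the body ${\cal B}_y=\{(i,j):|j|\le2M,\ |i-yj|\le8H/M\}$, of area $64H$. By regularity, $Q^{-3/4}{\cal B}_y$ contains no non-zero point of $\Z^2$.

For a), fix a regular $y_0\in I^+$. The vectors $(u,v)$ of all our fractions in $I^+$ lie in ${\cal B}_{y_0}$. By Minkowski's second theorem, in a suitable basis of $\Z^2$ they have coordinates $|z_1|\le Z_1$, $|z_2|\le Z_2$, where $Z_1Z_2\ll H$ and $1\le Z_1,Z_2\ll Q^{3/4}$. In these coordinates $[y,y']=z_1z_2'-z_2z_1'$.

There are only $Q^{o(1)}$ pairs $(D,D')$, so we fix one. By Parseval's identity in the variables $q$ and $q'$, the corresponding block of $A_I$ has norm at most
$$2\sup_{\theta\in\mathfrak m}\Bigl\|\Bigl(\Phi\Bigl({[y,y']\over dZ}\Bigr)e\Bigl({\theta[y,y']\over d}\Bigr)\Bigr)_{y,y'}\Bigr\|.$$
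By Fourier inversion of $\Phi$ it is enough to bound the matrices $(e(\theta'[y,y']))$ with $\theta'=(\theta+\xi/Z)/d$ and $|\xi|\le Q^{\eta/2}$. Choose a reduced $c/r$ with $r\le Q^{1-\eta/2}$ and $|\theta'-c/r|\le Q^{\eta/2-1}/r$. Then $r>Q^\eta$, since otherwise $\theta\in\mathfrak M$. Our matrix is a submatrix of the tensor product of $(e(\theta'z_1z_2'))$ and $(e(-\theta'z_2z_1'))$. By Vinogradov's bilinear estimate \cite[Chapter 13]{IK}, each factor has squared norm
$$\ll(Z_1Z_2/r+Z_1+Z_2+r)L\le Q^{1-\eta/2+o(1)}.$$
This proves a).

For b), fix ${\bf v}$. There are $O(J^\nu)$ choices of $b$. Fix $b$ and $b'$, and hence $d$ and $D'$. If (\ref{join}) is soluble, then $(b',u/d)$ divides $bq$ and so equals $1$. The difference $(i,j)$ of two solutions $(u',v')$ therefore lies in the lattice $D'\Z\times b'\Z$. It also satisfies $|j|\le M$ and $|i-yj|\le D'Q/M$. This region has area $4D'Q$ and is contained in ${\cal B}_y$, so its first minimum is at least $Q^{-3/4}$. It thus contains $O(Q/b'+Q^{3/4})$ points of the lattice. Summing over $Y<b'\le2Y$ gives b).

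For c), let $(u_1'/v_1',D_1',q')$ and $(u_2'/v_2',D_2',q')$ be active and joined to ${\bf v}$. By (\ref{join}) we have $q'\nmid u$ and $v_1'\equiv v_2'\pmod{q'}$. So $(i,j)=(u_1'-u_2',v_1'-v_2')/q'$ is an integer point with $|j|\le M/Q$ and $uj-vi=D_1'-D_2'$. It lies in $Q^{-3/4}{\cal B}_y$ and must vanish. Hence the two vertices coincide. Being joined is a symmetric relation, so b) and c) apply to rows and columns alike.\\

\noindent v) Random translates. Translation by an integer $c$ preserves regularity and $[y,y']$, and replaces $u$ by $u+cv$. Fix $I$, and let $c$ be uniformly distributed modulo the product of all primes of ${\cal S}\cup{\cal Q}$. We claim that
\begin{equation}
\label{random}
\|T_{I+c}\|^2\ll L^2J^\nu\quad{\rm with~probability~at~least}~1-3Q^3e^{-L}.
\end{equation}
Condition on $c$ modulo the primes of ${\cal S}$. This fixes the matrix $A_{I+c}$. A vertex with label $q$ is now active with probability $1/q$, and different labels behave independently. By (\ref{kap}), $A_{I+c}$ is the sum of a matrix with entries $\le2$ supported on the joined pairs, and a remainder with entries $O(Q^{3\eta-1})$.

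Let $C$ consist of the active columns of $A_{I+c}$, and $C_{q'}$ of those with label $q'$. By b) and c), the joined parts of the columns of $C_{q'}$ have disjoint supports of size $O(J^\nu Q)$. The remainder has squared Hilbert--Schmidt norm at most $Q^{6\eta+o(1)}$. So $\|C_{q'}\|^2\ll J^\nu Q$. By a), $\|\sum{\mathbb E}\,C_{q'}C_{q'}^*\|\le\|A_{I+c}\|^2/Q\le Q$. Lemma \ref{cher} now gives $\|C\|^2\ll LJ^\nu Q$.

The number of active columns joined to a given row is, by b) and c), a sum of independent indicators with mean $O(J^\nu)$. By Lemma \ref{cher} with $n=1$ it is $O(LJ^\nu)$ for every row. These two conclusions fail with probability at most $2Q^3e^{-L}$.

Fix the active columns so that both conclusions hold. Let $R_q$ consist of the active rows of $C$ with label $q$. Their joined parts have disjoint supports of size $O(LJ^\nu)$, and the remainder has squared Hilbert--Schmidt norm at most $Q^{6\eta-1+o(1)}$. So $\|R_q\|^2\ll LJ^\nu$. Also $\|\sum{\mathbb E}\,R_q^*R_q\|\le\|C\|^2/Q\ll LJ^\nu$. Lemma \ref{cher} yields (\ref{random}).\\

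\noindent vi) Conclusion. The fractions in the support of $g$ lie in $[0,c_1)$, where $c_1=\lceil5\Delta QN/M\rceil\ge\exp(L^{0.3})$. Put $R=\lceil\log Q\rceil$ and fix $I\subset[0,1)$.

As a function of $c$, the trace of $(T_{I+c}T_{I+c}^*)^R$ is a linear combination of at most $Q^{6R}$ indicators of residue classes, with coefficients of modulus at most $16^R$. Here $(16Q^6)^R=\exp(O(L^{0.2}))$. So its mean over $0\le c<c_1$ differs by $o(1)$ from its expectation in v). By (\ref{random}) that expectation is at most $Q^3(O(L^2J^\nu))^R$. Markov's inequality shows that $\|T_{I+c}\|\le L^2J^{\nu/2}$ for all but a proportion $Q^{-10}$ of these $c$.

There are $Bc_1\ll X$ intervals in all, and each exceptional one contributes $O(Q^6)$ to the sum in (\ref{rest}). By (\ref{pad}) and $s_J\ge1/\Delta$, the expression (\ref{rest}) is
$$\ll{Y\over s_J}\bigl(L^2J^{\nu/2}s_{J+\nu}QX+XQ^{-4}\bigr)\ll ZXL^2V^\nu J^{-\nu/2}\ll ZXL^{-47}.$$
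This proves (\ref{goal}). \qed

\section{Large prime factors of $p+1$}
\label{shift}
\begin{lem} {\rm (GRH).}
\label{mob}
Fix $\varepsilon>0$. Let $y\ge x^\varepsilon$, let $\psi$ be a Dirichlet character of modulus $\le y$, and let $|\tau|\le y$. Then
$$\sum_{d\le y,\ d~{\rm rough}}\mu(d)\psi(d)d^{-i\tau}\ll y^{1-1/(2\log W)}.$$
\end{lem}
{\it Proof}. The Dirichlet series is $L(s+i\tau,\psi)^{-1}\prod_{p\le W}(1-\psi(p)p^{-s-i\tau})^{-1}$. For $\Re s\ge1-1/\log W$ and $|\Im s|\le y$, the first factor is at most $\exp(O((\log y)^{0.1}))$ by GRH, and the product is $(\log W)^{O(1)}$. Apply Perron's formula, and note that $\log y/\log W\gg(\log y)^{1/4}$. \qed

\begin{Prop} {\rm (GRH).}
\label{level}
Fix $0<\varepsilon<1$ and coprime $a,f$. Let $|\lambda_g|\le1$, where $g$ runs over the integers $\le x^{1-\varepsilon}$ without prime factors $\le x^\varepsilon$. Put $F(n)=\sum_{g\mid n}\lambda_g$. Then
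$$\sum_{p\le x,\ p\equiv a\,({\rm mod}\,f)}F(p+1)\log p={x\over\varphi(f)}\sum_g{\lambda_g\over g}+o(x).$$
\end{Prop}
{\it Proof}. Note that $F(n)\ll1$ for $n\le x+1$, that $\sum_g1/g\ll1$, and that $F(kh)=F(h)$ for $k\in{\cal K}$. Put
$$S=\sum_{k\in{\cal K}}{1\over\varphi(k)},\qquad\Omega(n)={1\over S}\#\{k\in{\cal K}:k\mid n\}.$$
The sums of reciprocals of ${\cal S}$ and ${\cal Q}$ tend to infinity and $\nu$ is fixed. Hence $S\ge1$ and $\sum_{k,k'}1/\varphi({\rm lcm}(k,k'))\sim S^2$. As $kk'=x^{o(1)}$, GRH gives $\sum_{p\le x}(\Omega(p+1)-1)^2\log p=o(x)$. So we may insert the factor $\Omega(p+1)$. Using $\Lambda=\mu*\log$ we see that, up to $o(x)$, our sum equals
\begin{equation}
\label{split}
\sum_{dn\le x,\ dn\equiv a\,({\rm mod}\,f)\atop d,\,n~{\rm rough}}\mu(d)(\log n)\,\Omega(dn+1)F(dn+1).
\end{equation}

Put $U=x^{\varepsilon/10}$ and $\Pi=\prod_{p\le W}(1-1/p)$. Consider first the terms with $d\le U$. For given $d,k,g$ the variable $n$ lies in one reduced class mod $fkg$. By the fundamental lemma of the sieve \cite[Chapter 6]{IK}, the number of rough $n\le y$ in this class is
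$${\Pi y\over g\varphi(fk)}\bigl(1+O(\exp(-L^{0.2}))\bigr)+O(U).$$
So these terms give
$${\Pi x\over\varphi(f)}\sum_g{\lambda_g\over g}\sum_{d\le U,\ d~{\rm rough}}{\mu(d)\over d}\Bigl(\log{x\over d}-1\Bigr)+o(x).$$
The series $\sum_{d~{\rm rough}}\mu(d)d^{-s}$ has value $0$ and derivative $1/\Pi$ at $s=1$. By Lemma \ref{mob} the sum over $d$ is therefore $1/\Pi+o(1)$. This yields the main term.

In the remaining terms $d>U$ and $n>W$. Cut both ranges into intervals of ratio $1+L^{-5}$, which gives $O(L^{12})$ boxes. The boxes that cross the boundary $dn=x$ contribute $O(xL^{-3})$, by Shiu's bound in the classes $-1\bmod k$.

Next consider the terms with $|\log(n/d)|\le2L^{0.3}$. Apply the upper bound sieve first to $n$, in its class mod $k$, and then to $d$. This shows that the sum of their absolute values is $O(xL^{1.3}/\log^2W)=o(x)$.

In every other box we fix $d$ and $n$ modulo $f$ and apply Proposition \ref{typeII} to the coefficients $\mu(d)$ and $(\log n)/L$, the shorter variable playing the role of $m$. Condition (\ref{hyp}) follows from Lemma \ref{mob} on expanding in characters. Each box contributes $O(xL^{-13})$ to (\ref{split}). \qed\\

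Call $p\le x$ {\it suitable} if $p+1$ has no prime factor in $(x^{0.245},x^{0.67}]$. By a {\it Chebotarev set} we mean the set of primes whose Frobenius in a fixed finite Galois extension of $\Q$ lies in a given union of conjugacy classes.

\begin{Prop} {\rm (GRH).}
\label{half}
Let ${\cal C}$ be a Chebotarev set of primes $p\equiv a\pmod f$, of density at least $1/(2\varphi(f))$. For all large $x$ it contains at least $x/(100\varphi(f)L)$ suitable primes.
\end{Prop}
{\it Proof}. Give $p\le x$ the weight
$${\rm wt}(p)={\log p\over L}\sum_{\ell\mid p+1,\ \ell>\sqrt x}\log\ell\le\log(x+1).$$
We first show that a Chebotarev set of density $\delta$ has total weight $(\delta/2+o(1))x$. The sum of $\log p\,\log(p+1)$ over the set is $(\delta+o(1))xL$. Expand $\log(p+1)=\sum_{\ell^j\mid p+1}\log\ell$. The terms with $j\ge2$ give $O(x)$. Those with $j=1$ and $\sqrt x/L^3<\ell\le\sqrt x$ give $O(x\log L)$, by the Brun--Titchmarsh inequality. For all but finitely many $\ell$ the defining field is linearly disjoint from $\Q(\zeta_\ell)$. The effective Chebotarev theorem in the compositum then shows that the terms with $j=1$ and $\ell\le\sqrt x/L^3$ give
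$$\sum_{\ell\le\sqrt x/L^3}\Bigl({\delta x\over\ell-1}+O(\sqrt xL^2)\Bigr)\log\ell+O(x)=\Bigl({\delta\over2}+o(1)\Bigr)xL.$$
The assertion follows by subtraction.

Measure weight in units of $x/\varphi(f)$. The class $a\bmod f$ has weight $1/2+o(1)$, and ${\cal C}$ has weight at least $1/4+o(1)$. Apply Proposition \ref{level} with $\varepsilon=0.001$ and $\lambda_g=(\log\ell)/L$, supported on
\begin{eqnarray*}
g=\ell,&&x^{0.76}<\ell\le x^{0.999},\\
g=\ell\ell',&&x^{0.67}<\ell\le x^{0.75},\quad x^{0.17}<\ell'\le x^{0.245}.
\end{eqnarray*}
At most one such $g$ divides $p+1$. If one does, then $p$ is suitable and ${\rm wt}(p)=\lambda_g\log p$. So the suitable primes in the class have weight at least
$$0.239+0.08\log{0.245\over0.17}+o(1)>0.268.$$
Those in ${\cal C}$ therefore have weight at least $0.268+1/4-1/2+o(1)>0.017$. \qed

\section{Proof of the main results}
\label{proof}
\begin{lem} {\rm (GRH).}
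\label{super}
Let $c$ be favourable and $f\ge1$. Then the supersingular primes $p\equiv c\pmod f$ in ${\cal P}_{E,P}$ have positive lower density.
\end{lem}
{\it Proof}. Replace $f$ by a multiple such that $6\mid f$ and $\Q(\zeta_f)$ contains the maximal abelian subfield of $K(E[6],P_2,P_3)$. For large $w$ let $f_w$ be the product of $f$ and all $\ell\le w$ with $\ell\nmid f$. Consider the reduced classes $a\bmod f_w$ with $a\equiv c\pmod f$ and $a\not\equiv-1\pmod\ell$ for $5\le\ell\le w$. Since $c$ is favourable, there are $\gg\varphi(f_w)/\log w$ of them, with a constant independent of $w$.

The primes in such a class are supersingular, and $i_p$, which divides $p+1$, has no prime factor in $[5,w]$. Those with $(i_p,6)=1$ form a Chebotarev set of relative density $\delta(c)\ge1/2$. So by Proposition \ref{half}, for large $x$ there are $\gg x/(L\log w)$ suitable primes in these classes for which $i_p$ has no prime factor $\le w$.

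If such a prime has $i_p>1$, then it is counted in Lemma \ref{tail}. This excludes $O(x/(wL)+x^{0.99}L)$ primes. It remains to fix $w$ large enough. \qed\\

\noindent{\it Proof of Theorem} \ref{main}. Clearly i) implies ii) and ii) implies iii). Assume iii). If some supersingular $p\ge5$ has $(i_p,6)=1$, then a Frobenius element at $p$ satisfies the hypothesis of Lemma \ref{dich}. According to the alternative that holds there, i) follows from Lemma \ref{super} or from Lemma \ref{ord}. If there is no such $p$, then for $w\ge3$ all large primes in iii) split in $K$, and Lemma \ref{ord} applies. \qed\\

\noindent{\it Proof of Theorem} \ref{main1}. Let $\sigma_0$ be a Frobenius element at the given prime, so that $\chi(\sigma_0)\equiv a\pmod f$. No odd $\ell\mid f$ has $a\equiv-1\pmod\ell$. So Lemma \ref{dich} provides a favourable $c\equiv a\pmod f$, and we invoke Lemma \ref{super}. \qed

\section{Applications}
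\label{applic}
The proof of Theorem \ref{main} gives the following test, valid for every $K$.
\begin{Thm} {\rm (GRH).}
\label{one}
If $(i_p,6)=1$ for a single supersingular prime $p\ge5$, then ${\cal P}_{E,P}$ has positive lower density.
\end{Thm}
Take for instance $P=(1,3)$ on $y^2=x^3+8$. It has infinite order, as $2P$ has abscissa $-7/4$, and it generates the group $E(\F_5)$ of order $6$. So $P$ is primitive for a positive proportion of the primes, although it is primitive for no split prime.

For the other family mentioned in the introduction the answer is completely explicit.
\begin{Thm} {\rm (GRH).}
Let $P=(x_0,y_0)$ be a point of infinite order on $y^2=x^3+n^2x$, where $n\ge1$ is an integer. If $x_0$ is a rational square, then ${\cal P}_{E,P}$ is finite. Otherwise it has positive lower density.
\end{Thm}
{\it Proof}. For $p\nmid2n$ the abscissa induces the $2$-isogeny descent map $E(\F_p)\to\F_p^*/\F_p^{*2}$, which is a surjective homomorphism. If $x_0$ is a square, it follows that $i_p$ is even for all large $p$.

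Otherwise, as $x_0>0$, there are infinitely many $p$ modulo which $-1$, $3$ and $x_0$ are all non-residues. A large such $p$ is supersingular, and $3\nmid p+1$. The group $E(\F_p)$ has only one point of order $2$, and $P\notin2E(\F_p)$. Thus $(i_p,6)=1$, and Theorem \ref{one} applies. \qed\\

An example is the point $(2,20)$ on $y^2=x^3+196x$.

\end{document}
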